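\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\rr}{\mathbb R}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\jj}{\mathrm j}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sk}{\mathsf k}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\wick}[1]{{:}\,#1\,{:}}

\begin{document}
\title{Thermal Quantum Fields at Arbitrary Chemical Potential in 1+1 Space-time Dimensions: Existence and Uniqueness}
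\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider neutral and charged scalar fields in 1+1 space-time dimensions with a polynomial interaction of degree at least four and no cutoffs. We prove that there is exactly one KMS state for each positive temperature and each real chemical potential. No invariance, temperedness or smallness assumption is made. This state is the local norm limit of equilibrium states with arbitrary boundary conditions. The proof rests on a local energy bound, which we derive from the KMS condition alone. Uniqueness fails for the free field and for the exponential interaction.
\end{abstract}

\tableofcontents

\section{Introduction}

A self-interacting charged scalar field on the line has the formal Hamiltonian
\[
H=\int\bigl(\pi^*\pi+\partial_x\varphi^*\partial_x\varphi+m^2\varphi^*\varphi+P(\varphi^*\varphi)\bigr)\,\dd x
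\]
and a conserved charge $Q$. Its equilibrium states at inverse temperature $\beta$ and chemical potential $\mu$ are the KMS states for the dynamics generated by $H-\mu Q$. The free field is stable only for $|\mu|<m$. With an interaction one expects every real $\mu$ to be allowed. Since space is one-dimensional, one also expects the equilibrium state to be unique.

H\o egh-Krohn \cite{HK2} constructed the thermodynamic limit of the neutral models at all temperatures, using Euclidean methods. G\'erard and J\"akel \cite{GeJ1} constructed spatially cutoff neutral and charged models at $\mu=0$, by means of the stochastically positive KMS systems of Klein and Landau \cite{KL}. They named the study of different chemical potentials as one of their aims, but showed that stochastic positivity is lost for $\mu\neq0$. In \cite{GeJ2} they removed the cutoff in the neutral case. The perturbation theory of \cite{DJP} needs no stochastic positivity, but it produces states which are normal with respect to the unperturbed one, and so does not remove the cutoff. In the sense of formal power series, a chemical potential is treated in \cite{BFP}. We know of no non-perturbative construction without cutoff for $\mu\ne0$.

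The results of \cite{HK2,GeJ2} say that a particular family of approximating states has a single limit. They do not exclude other KMS states, and J\"akel and Robl \cite[Sect.~4]{JR} list uniqueness of the KMS state of the $P(\phi)_2$ model as an open problem. Uniqueness is known for quantum spin chains with bounded surface energy \cite{Ar2,Ki} and for completely rational conformal nets \cite{CLTW}. For a scalar field the surface energy is unbounded, and this matters: we shall see that the exponential model, whose thermodynamic limit is also constructed in \cite{HK2}, has uncountably many KMS states at each temperature.

In this paper we settle both questions for polynomial interactions of degree at least four. {\em For all $\beta>0$ and $\mu\in\rr$ the model without cutoffs has one and only one KMS state} (Theorem~\ref{main}). It is invariant under translations and gauge transformations, clusters in space, and depends continuously on $(\beta,\mu)$. We do not obtain a rate of clustering, nor analyticity in $(\beta,\mu)$.

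\subsection{Content of this paper}

Section~\ref{s2} introduces the models and the notion of a {\em local KMS state}, that is, an equilibrium state in an interval with an arbitrary system coupled to it from outside. Section~\ref{s3} contains two lower bounds for Wick polynomials.

In Section~\ref{s4} we construct an isometry which moves the content of an interval into a second copy of the system, and we bound the energy which this costs. It is a variant of the partition of unity in Fock space used by Derezi\'nski and G\'erard \cite{DG}. Ours has to be strictly local. The obvious local choice costs an infinite energy, and we correct it by a shear.

Section~\ref{s5} contains the main estimate: on a fixed interval, all local KMS states lie in one compact set. The KMS condition enters as an energy-entropy inequality, in the spirit of passivity \cite{PW}. It bounds the energy in an interval by half the energy in a slightly larger one, and we iterate this as in elliptic regularity theory \cite{GG}. Local energy bounds were used by Glimm and Jaffe \cite{GJ} to construct the vacuum.

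Existence is proved in Section~\ref{s6} and uniqueness in Section~\ref{s7}. The uniqueness proof follows the surface energy idea of \cite{Ar2,Ki}. We permute three copies of the system inside a long interval, using disorder operators (see \cite{Mu}), and the main estimate controls the effect of the two end points. The main results are collected in Section~\ref{s8}.

\section{Scalar fields and their KMS states}\label{s2}

\subsection{Local algebras}

Fix $N\geq1$ and $m>0$. Let $\mathfrak h=L^2(\rr;\mathbb C^N)$, $D=-\ii\partial_x$ and $\epsilon=(D^2+m^2)^{1/2}$. On the Fock space $\cH=\Gamma(\mathfrak h)$ with vacuum $\Omega$ we set $H_0=\dG(\epsilon)$, $\cN=\dG(1)$ and, for real $f$,
\[
\phi(f)=\tfrac1{\sqrt2}\bigl(a^*(\epsilon^{-1/2}f)+a(\epsilon^{-1/2}f)\bigr),\qquad
\pi(f)=\tfrac\ii{\sqrt2}\bigl(a^*(\epsilon^{1/2}f)-a(\epsilon^{1/2}f)\bigr).
\]
Let $\cD$ be the span of the vectors $a^*(f_1)\cdots a^*(f_k)\Omega$ with Schwartz functions $f_i$. We identify $\cH$ with the $L^2$ space of the Gaussian field $\phi$, and write $\mathbb P$, $\mathbb E$ for probability and expectation. The form domain of an operator $A$ is denoted by $\cQ(A)$.

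For a bounded open interval $I$, let $\cR(I)$ be the von Neumann algebra generated by the $\e^{\ii(\phi(f_1)+\pi(f_2))}$ with $f_i\in C_0^\infty(I;\rr^N)$. We put $I_r=\,]-r,r[$ and $\cR_r=\cR(I_r)$. The {\em field algebra} $\cA$ is the norm closure of $\bigcup_r\cR_r$. Space translations are denoted by $\alpha_x$. We use the following result of Araki \cite{Ar1}.
\begin{itemize}
\item[(F1)] $\cR(I)$ is a factor of type III. An operator belongs to $\cR(I)$ if and only if it commutes with all $\cR(J)$ such that $J\cap I=\emptyset$.
\end{itemize}

\subsection{Interacting dynamics}\label{dyn}

Let $P$ be a real polynomial on $\rr^N$ of degree $2n$, with leading homogeneous part $P_{2n}$. We assume that
\begin{equation}\label{hyp}
n\geq2,\qquad P_{2n}(\xi)>0\quad\text{for }\xi\neq0.
\end{equation}
Let $\jj$ be a real antisymmetric $N\times N$ matrix such that $P(\e^{t\jj}\xi)=P(\xi)$ for all $t$. The {\em charge} is $Q=\dG(-\ii\jj)$. The neutral $P(\phi)_2$ model corresponds to $N=1$, $\jj=0$. The charged $P(\varphi^*\varphi)_2$ model corresponds to $N=2$, with $\jj$ the generator of rotations and $P$ a polynomial in $|\xi|^2$.

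For bounded $g\geq0$ of compact support let $V(g)=\int g(x)\wick{P(\phi(x))}\dd x$, Wick ordered with respect to the vacuum. The following facts are standard \cite{GJ,SHK,Si}; their proofs do not depend on $N$. The inequality (F3) is the Federbush--Gross bound \cite{Gr}.
\begin{itemize}
\item[(F2)] $V(g)$ and $\e^{-V(g)}$ belong to all $L^p$, $p<\infty$. The operator $H_0+V(g)$ is essentially selfadjoint on $\cD$; its closure is denoted by $H_g$. If $g=0$ a.e.\ outside $I$, then $V(g)$ is affiliated to $\cR(I)$.
\item[(F3)] $\gamma\cN+F\geq-\frac\gamma2\log\mathbb E\,\e^{-2F/\gamma}$ for $\gamma>0$ and real $F\in L^2$.
\item[(F4)] If $A\in\cR(I)$ and $J=I+[-|t|,|t|]$, then $\e^{\ii tH_g}A\e^{-\ii tH_g}$ belongs to $\cR(J)$ and depends only on $g_{|J}$.
\end{itemize}
By (F3) the negative part of $V(g)$ is bounded by $\frac12H_0+C$. Hence $H_g\geq\frac12H_0-C$, and $H_g$ is the form sum of $H_0$ and $V(g)$ on $\cQ(H_0)\cap\cQ(|V(g)|)$.

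The group $\e^{\ii tQ}$ commutes with $H_g$ and preserves each $\cR(I)$. For $\mu\in\rr$ the formula
\[
\tau^\mu_t(A)=\e^{\ii t(H_g-\mu Q)}A\,\e^{-\ii t(H_g-\mu Q)},\qquad A\in\cR(I),\quad g=1\text{ on }I+[-|t|,|t|],
\]
therefore defines a group of automorphisms of $\cA$, which commutes with $\alpha_x$.

\subsection{KMS states}

A state $\omega$ on $\cA$ is a {\em $(\beta,\mu)$-KMS state} if for all $A,B\in\cA$ there is a bounded continuous function $F$ on $\{0\le\mathrm{Im}\,z\leq\beta\}$, holomorphic in the interior, with
\[
F(t)=\omega(A\tau_t^\mu(B)),\qquad F(t+\ii\beta)=\omega(\tau^\mu_t(B)A),\qquad t\in\rr.
\]
We recall the usual consequences \cite[Sect.~5.3]{BR}. In the GNS representation $\pi_\omega$ the dynamics is implemented by a strongly continuous group $\e^{\ii tL}$ with $L\Omega_\omega=0$. The vector $\Omega_\omega$ is separating for $\pi_\omega(\cA)''$, it defines a KMS state on this algebra, and its modular operator is $\e^{-\beta L}$.

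Moreover $\pi_\omega$ is normal on each $\cR(I)$, as shown by Takesaki and Winnink \cite{TW}. Indeed, let $z\in\pi_\omega(\cR(I))''$ be the central projection onto the singular part of $\pi_\omega{}_{|\cR(I)}$. The singular functional $(\Omega_\omega,z\pi_\omega(\cdot)\Omega_\omega)$ vanishes on some projection $e\neq0$, so $z\pi_\omega(e)=0$. By (F1) $e$ is equivalent to $1$, whence $z=0$.

\begin{definition}
A state $\omega$ on $\cR_R$ is a {\em local $(\beta,\mu)$-KMS state} if $\omega=\hat\omega\circ\iota$, where $\hat\omega$ is a normal $\beta$-KMS state of some $W^*$-dynamical system $(\cM,\hat\tau)$, and $\iota\colon\cR_R\to\cM$ is a normal unital $*$-homomorphism such that
\[
\hat\tau_t(\iota(A))=\iota(\tau_t^\mu(A))\qquad\text{for }A\in\cR_r,\quad r+|t|\leq R.
\]
\end{definition}

The restriction of a $(\beta,\mu)$-KMS state to any $\cR_R$ is thus a local $(\beta,\mu)$-KMS state.

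\section{Lower bounds for Wick polynomials}\label{s3}

We identify $z\in\mathfrak h$ with the real Cauchy data $(\varphi,\varpi)$ given by
\[
z=\tfrac1{\sqrt2}\bigl(\epsilon^{1/2}\varphi+\ii\epsilon^{-1/2}\varpi\bigr).
\]
For a quadratic form $q(z)=(z,\mathsf az)+\mathrm{Re}(z,\mathsf b\bar z)$ with $\mathsf b^T=\mathsf b$, let $\wick q$ be the form on $\cD$ obtained by substituting $a^*,a$ for $\bar z,z$ in normal order. For instance $H_0=\wick{h_0}$ and $Q=\wick{(\varphi,\jj\varpi)}$, where
\[
h_0(z)=(z,\epsilon z)=\tfrac12\|\varpi\|^2+\tfrac12\|\epsilon\varphi\|^2.
\]

\begin{lemma}\label{quad}
Let $\mathsf a$ be selfadjoint with domain containing the Schwartz functions, and let $\mathsf b$ be Hilbert--Schmidt. If $q(z)\geq\gamma\|z\|^2$ on the domain of $\mathsf a$, with $\gamma>0$, then $\wick q\geq-(2\gamma)^{-1}\|\mathsf b\|^2_{\HS}$.
\end{lemma}
\begin{proof}
Multiplying $z$ by a phase gives $|(z,\mathsf b\bar z)|\leq(z,\mathsf az)-\gamma\|z\|^2$. So $\mathsf a\geq\gamma$, and the symmetric Hilbert--Schmidt operator $\mathsf a^{-1/2}\mathsf b\,\bar{\mathsf a}^{-1/2}$ has norm less than $1$. Under these conditions \cite[Thm.~2]{NNS} states that $\wick q\geq-\frac12\|\mathsf b\,\bar{\mathsf a}^{-1/2}\|^2_{\HS}$.
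\end{proof}

The next lemma is Nelson's bound, with control of the constants.

\begin{lemma}\label{nelson}
Fix $g$ and $\gamma>0$. There are $C,p$ with the following property. Let $F(x,\xi)$ be a real polynomial in $\xi$ of degree $2n$, with measurable coefficients bounded by $M\geq2$ and leading part $F_{2n}(x,\xi)\geq\gamma|\xi|^{2n}$. Then
\[
\tfrac18H_0+\int g(x)\wick{F(x,\phi(x))}\dd x\geq-CM^p.
\]
\end{lemma}
\begin{proof}
Call the integral $V$. For $\lambda\geq M$ define $V_\lambda$ by replacing $\phi$ with its mollification $\phi_\lambda$ at length scale $\e^{-\lambda}$. The variance of $\phi_\lambda(x)$ is $O(\lambda)$. Hence $\wick{F(x,\phi_\lambda(x))}$ is an ordinary polynomial with leading part $F_{2n}$ and other coefficients $O(\lambda^{n+1})$. It follows that $V_\lambda\geq-C\lambda^p$ with $p=2n(n+1)$.

The usual kernel estimate and hypercontractivity \cite[Ch.~I and V]{Si} give, for some $\kappa>0$ and all $q\geq2$,
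\[
\|V-V_\lambda\|_{L^q}\leq Cq^nM\e^{-2\kappa\lambda}\leq C'q^n\e^{-\kappa\lambda}.
\]
Chebyshev's inequality, with $q$ a small multiple of $\e^{\kappa\lambda/n}$, yields
\[
\mathbb P(V<-C\lambda^p-1)\leq C\exp(-c\,\e^{\kappa\lambda/n}).
\]
Summing over $\lambda\in M+\mathbb N$ we get $\mathbb E\,\e^{-tV}\leq\e^{t(CM^p+1)}+C_t$, with $C_t$ independent of $M$. Now apply (F3) and $H_0\geq m\cN$.
\end{proof}

\section{Localization of the energy}\label{s4}

Fix $R\geq1$, $\mu_0\geq0$ and $g\in C_0^\infty(\rr)$ with $0\le g\leq1$ and $g=1$ on $I_R$. Let $H=H_g+\mathrm{const}$, the constant being such that $H\geq1+\frac12H_0$. In particular $|Q|\leq CH$. We also use
\[
Y=\dG(b),\qquad b=(D^2+x^2)^{1/2}\geq1.
\]
The eigenvalues of $b$ are $\sqrt{2k+1}$, each with multiplicity $N$. So $Y$ has compact resolvent, and
\begin{equation}\label{Z}
Z(t):=\mathrm{Tr}\,\e^{-tY}\quad\text{satisfies}\quad0\leq\log Z(t)\leq Ct^{-2},\qquad t>0.
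\end{equation}

\begin{proposition}\label{loc}
For $r>0$ and $0<\ell\leq1$ with $r+\ell\leq R$ there is an isometry $W=W_{r,\ell}\colon\cH\to\cH\otimes\cH$ with the following properties.
\begin{itemize}
\item[(i)] $WA=(1\otimes A)W$ for $A\in\cR_r$, and $WA=(A\otimes1)W$ for $A\in\cR_{r+\ell}'$.
\item[(ii)] $W\e^{\ii tQ}=(\e^{\ii tQ}\otimes\e^{\ii tQ})W$.
\item[(iii)] $W$ maps $\cQ(H)$ into $\cQ(H\otimes1+1\otimes H)$, and for $|\mu|\leq\mu_0$
\[
W^*\bigl(H\otimes1+1\otimes(H+\mu Q)\bigr)W\leq\tfrac54H+C\ell^{-p}.
\]
\item[(iv)] $W^*(1\otimes Y)W\leq C\ell^{-p}H$, and $W\cD\subset\cQ(Y\otimes1)$.
\end{itemize}
The inequalities hold as forms on $\cQ(H)$, with $C,p$ independent of $r$ and $\ell$.
\end{proposition}

The rest of this section contains the proof. A quantity is called {\em moderate} if it is bounded by $C\ell^{-p}$ for some such $C,p$.

Let $\Psi^d$ be the class of matrix-valued pseudodifferential operators, depending on $(r,\ell)$, whose symbols $\sigma(x,k)$ are such that
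\[
\sup_{x,k}\ \langle x\rangle^l\langle k\rangle^{j-d}|\partial_x^i\partial_k^j\sigma(x,k)|
\]
is moderate for all $i,j,l$. The standard calculus \cite[Sect.~18.1]{Ho} applies, since each of its estimates involves finitely many seminorms. Orders add under composition. Multiplication by $\epsilon^t$ raises the order by $t$, and a commutator with $\epsilon^t$ raises it by $t-1$. Elements of $\Psi^0$ have moderate norm, elements of $\Psi^{-1}$ have moderate Hilbert--Schmidt norm, and elements of $\Psi^{-2}$ have continuous kernels with moderate supremum.

\subsection{Construction of the isometry}

Fix a smooth function $\theta_0$ with values in $[0,\pi/2]$, equal to $\pi/2$ on $]-\infty,\frac13]$ and to $0$ on $[\frac23,\infty[$, with $|\theta_0'|\leq10$. Fix $\chi_0\in C_0^\infty(I_1)$ with values in $[0,1]$, equal to $1$ near $0$. Set
\[
\theta(x)=\theta_0\Bigl(\frac{|x|-r}\ell\Bigr),\quad c=\cos\theta,\quad s=\sin\theta,\quad
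\chi(x)=\tfrac12\,\mathrm{sgn}(x)\,\chi_0\Bigl(\frac{80x}\ell\Bigr),
\]
and $Sf=\chi*(\theta'f)$. Then $\|S\|\leq\frac18$, and the kernel of $S$ is supported in $\{r<|x|,|y|<r+\ell\}$. Since $\chi'-\delta$ is smooth, $S\in\Psi^{-1}$, with symbol $\theta'(x)/(\ii k)$ for $|k|\geq1$ modulo order $-2$. On pairs of $N$-component fields define
\[
O=\begin{pmatrix}c&-s\\ s&c\end{pmatrix},\qquad
G=O\begin{pmatrix}1&S\\0&1\end{pmatrix},\qquad
G^{-T}=O\begin{pmatrix}1&0\\-S^T&1\end{pmatrix}.
\]
Both $G-1$ and $G^{-T}-1$ belong to $\Psi^0$. The shear $S$ is chosen so that
\begin{equation}\label{cancel}
G^T\epsilon G-\epsilon\in\Psi^{-1}.
\end{equation}
To see this, note that $O^TO'=\theta'\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Modulo $\Psi^{-1}$, the operator $O^T[\epsilon,O]$ has symbol $-\ii k\epsilon(k)^{-1}O^TO'$, and the shear adds $\left(\begin{smallmatrix}0&\epsilon S\\ S^T\epsilon&0\end{smallmatrix}\right)$. So the diagonal entries in \eqref{cancel} vanish modulo $\Psi^{-1}$, and the upper right entry has symbol $\ii\theta'\,(k/\epsilon(k)-\epsilon(k)/k)$, which is of order $-2$. The lower left entry is its adjoint.

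Consider the symplectic map $(\Phi,\Pi)\mapsto(G\Phi,G^{-T}\Pi)$ on pairs of Cauchy data. On $\mathfrak h\oplus\mathfrak h$ it reads $w\mapsto\sA w+\sB\bar w$, where $\sA-1\in\Psi^0$ and, by \eqref{cancel},
\[
\sB=\tfrac12\epsilon^{-1/2}G^{-T}(G^T\epsilon G-\epsilon)\epsilon^{-1/2}\in\Psi^{-2}.
\]
By Shale's theorem \cite{Sh} there is a unitary $U$ on $\cH\otimes\cH=\Gamma(\mathfrak h\oplus\mathfrak h)$, with non-zero vacuum expectation value, such that the field operators satisfy $U^*\Phi U=G\Phi$ and $U^*\Pi U=G^{-T}\Pi$. We set
\[
Wv=U(v\otimes\Omega).
\]

On $I_r$ conjugation by $U$ turns the fields of the second copy into those of the first. Outside $I_{r+\ell}$ it acts trivially. With (F1) this gives (i). Since $G$ commutes with $\jj$, the operator $U$ commutes with $\e^{\ii tQ}\otimes\e^{\ii tQ}$ up to a phase. Taking vacuum expectation values shows that the phase is $1$, which gives (ii).

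\subsection{Quadratic terms}

Let $z_1\oplus z_2$ be the image of $z\oplus0$ under the symplectic map. Its Cauchy data are
\begin{equation}\label{out}
(\varphi_1,\varpi_1)=(c\varphi,\ c\varpi+sS^T\varpi),\qquad(\varphi_2,\varpi_2)=(s\varphi,\ s\varpi-cS^T\varpi).
\end{equation}
Let $\sk\geq0$ be bounded on $\mathfrak h\oplus\mathfrak h$, and let $f_j=\sk^{1/2}e_j$ for an orthonormal basis $(e_j)$. For $v\in\cD$,
\begin{equation}\label{sum}
(Wv,\dG(\sk)Wv)=\sum_j\bigl\|\bigl(a(\sA^*f_j)+a^*(\overline{\sB^*f_j})\bigr)\,v\otimes\Omega\bigr\|^2.
\end{equation}
Normal ordering the right-hand side gives, on $\cD$,
\begin{equation}\label{pull}
W^*\dG(\sk)W=\wick{(z_1\oplus z_2,\sk\,(z_1\oplus z_2))}+\mathrm{Tr}(\sB^*\sk\sB).
\end{equation}
By linearity this holds for all bounded selfadjoint $\sk$.

The operator $\langle x\rangle^{-1}$ is bounded on $L^2$ and from $H^1$ to the domain of $b$. By interpolation $b^{1/2}\langle x\rangle^{-1}\epsilon^{-1/2}$ is bounded. As $\sB\in\Psi^{-2}$ and $\sA_{21}\in\Psi^0$, the norms
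\[
\|\epsilon^{1/2}\sB\|_{\HS},\qquad\|b^{1/2}\sB\|_{\HS},\qquad\|b^{1/2}\sA_{21}\epsilon^{-1/2}\|
\]
are moderate. By monotone convergence, \eqref{pull} is therefore valid, with both sides finite, for $\sk=\epsilon\oplus\epsilon$, $b\oplus0$ and $0\oplus b$. For the last choice \eqref{sum} gives
\[
W^*(1\otimes Y)W\leq2\,\dG(\sA_{21}^*b\,\sA_{21})+2\|b^{1/2}\sB\|_{\HS}^2(\cN+1)\leq C\ell^{-p}H
\]
on $\cD$. As $\cD$ is a core for $H$, this proves (iv).

From \eqref{out} and \eqref{pull} we obtain, up to a moderate constant,
\begin{equation}\label{kin}
W^*\bigl(H_0\otimes1+1\otimes(H_0+\mu Q)\bigr)W=H_0+\wick{q_\mu},
\end{equation}
where
\[
q_\mu=\tfrac12\|\theta'\varphi\|^2+\tfrac12\|S^T\varpi\|^2+\mu\bigl(s\varphi,\jj(s\varpi-cS^T\varpi)\bigr).
\]
Since $\|S\|\leq\frac18$ and $g=1$ on the support of $\theta$, we have $q_\mu\leq\frac1{32}\|\varpi\|^2+M(\varphi,g\varphi)$ with $M=C\ell^{-2}$. Hence
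\[
q:=\tfrac18h_0+M(\varphi,g\varphi)-q_\mu\geq\tfrac1{16}h_0\geq\tfrac m{16}\|z\|^2.
\]
In the variables $z,\bar z$, every term of $q-\frac18h_0$ has coefficients in $\Psi^{-1}$, except for $-\mu(\varphi,\jj s^2\varpi)$. Modulo $\Psi^{-1}$ this term equals $-\mu(z,-\ii\jj s^2z)$. Thus $q$ has $\mathsf a=\frac18\epsilon+{}$a bounded operator, and $\mathsf b\in\Psi^{-1}$. Lemma~\ref{quad} gives
\begin{equation}\label{qbound}
\wick{q_\mu}\leq\tfrac18H_0+M\int g(x)\wick{|\phi(x)|^2}\dd x+C\ell^{-p}.
\end{equation}

\subsection{The interaction}

In the state $\Omega\otimes\Omega$ the field $(G\Phi)_i$, $i=1,2$, is Gaussian with covariance
\[
\tfrac12(G\epsilon^{-1}G^T)_{ii}=\tfrac12\epsilon^{-1}+\kappa_i.
\]
Here $\kappa_i\in\Psi^{-2}$, because $O$ is orthogonal and $S\in\Psi^{-1}$. Its kernel is continuous, and $\kappa_i(x):=\kappa_i(x,x)$ is moderate. Put $P_i(x,\cdot)=\e^{\kappa_i(x)\Delta_\xi/2}P$.

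Conjugate $V(g)\otimes1$ or $1\otimes V(g)$ by $U$, first for mollified fields and then in the limit. By Wick reordering the result is multiplication by $\int g(x)\wick{P_i(x,(G\Phi)_i(x))}\dd x$, now ordered with respect to the covariance of $(G\Phi)_i$. The limit exists in all $L^p$, since this covariance has only a logarithmic singularity. In particular $W\cD$ lies in the domains of $V(g)\otimes1$ and $1\otimes V(g)$.

Integrating out the second field replaces $(G\Phi)_1$ by $c\phi$ and $(G\Phi)_2$ by $s\phi$ inside the Wick products. Hence, on $\cD$,
\begin{equation}\label{pot}
W^*\bigl(V(g)\otimes1+1\otimes V(g)\bigr)W=V(g)+\int g(x)\wick{P^\sharp(x,\phi(x))}\dd x,
\end{equation}
where
\[
P^\sharp(x,\xi)=P_1(x,c(x)\xi)+P_2(x,s(x)\xi)-P(\xi).
\]
The coefficients of $P^\sharp$ are moderate, and its part of degree $2n$ is $(c^{2n}+s^{2n}-1)P_{2n}\leq0$.

By \eqref{kin}, \eqref{qbound} and \eqref{pot}, on $\cD$,
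\begin{multline*}
\tfrac54H-W^*\bigl(H\otimes1+1\otimes(H+\mu Q)\bigr)W\\
\geq\tfrac18H_0+\int g(x)\wick{\bigl(\tfrac14P(\phi)-P^\sharp(x,\phi)-M|\phi|^2\bigr)}\dd x-C\ell^{-p}.
\end{multline*}
Because $n\geq2$, the polynomial under the integral has leading part at least $\frac14P_{2n}$. Lemma~\ref{nelson} now gives the inequality in (iii) on $\cD$. The case $\mu=0$ shows that $W$ is continuous from $\cQ(H)$ to $\cQ(H\otimes1+1\otimes H)$, and the inequality extends to $\cQ(H)$ for all $|\mu|\le\mu_0$. This completes the proof of Proposition~\ref{loc}. \qed

\section{An a priori bound for local KMS states}\label{s5}

\begin{theorem}\label{apriori}
Let $r_0,\beta_0>0$ and $\mu_0\geq0$. There is a norm compact set of normal states on $\cR_{r_0}$ which contains the restriction of every local $(\beta,\mu)$-KMS state on $\cR_{r_0+7}$ with $\beta\geq\beta_0$ and $|\mu|\leq\mu_0$.
\end{theorem}

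We use Section~\ref{s4} with $R=r_0+7$. Let $\omega$ be a local $(\beta,\mu)$-KMS state on $\cR_R$, and write $K=H-\mu Q$, $\tau=\tau^\mu$. Normal positive functionals on $\mathcal B(\cH)$ are evaluated on quadratic forms by means of their density matrices. Define
\[
\Theta_{r,\ell}(X)=W_{r,\ell}^*(1\otimes X)W_{r,\ell},\qquad X\in\mathcal B(\cH).
\]
By Proposition~\ref{loc}(i) this normal, unital, completely positive map takes values in $\cR_{r+\ell}$, and
\begin{equation}\label{module}
\Theta_{r,\ell}(AX)=A\,\Theta_{r,\ell}(X),\qquad A\in\cR_r.
\end{equation}

\subsection{Regularization}

We do not yet know that $\omega$ has finite local energy, so we first modify it. For $\lambda>0$ let $e_\lambda$ be the spectral projection of $H$ for $[0,\lambda]$, and set
\[
B_0=\Theta_{r_0+4,1}(e_\lambda),\qquad B=\int_{-1}^1(1-|t|)\,\tau_t(B_0)\,\dd t\in\cR_{R-1},\qquad\psi=\omega(B\,\cdot\,B).
\]
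Then $0\leq B\leq1$ and $\|\tau_t(B)-B\|\leq2|t|$. As $\lambda\to\infty$, $B\to1$ strongly, so $\psi\to\omega$ in norm. Define the {\em local energy} of $\psi$ by
\[
E(r)=\inf\bigl\{\sigma(H)\mid\sigma\text{ normal and positive on }\mathcal B(\cH),\ \sigma=\psi\text{ on }\cR_r\bigr\}.
\]
This is a non-decreasing function of $r$.

\begin{lemma}\label{finite}
$E(r_0+2)<\infty$.
\end{lemma}
\begin{proof}
Let $A\in\cR_{r_0+3}$ and $|t|\leq1$. By \eqref{module}, and since $e_\lambda$ commutes with $K$,
\[
\|A\tau_t(B_0)\|=\|\Theta_{r_0+4,1}(\tau_{-t}(A)e_\lambda)\|\leq\|\tau_{-t}(A)e_\lambda\|=\|Ae_\lambda\|.
\]
So $\|AB\|\leq\|Ae_\lambda\|$, and $\psi(X)\leq\|e_\lambda Xe_\lambda\|$ for $0\leq X\in\cR_{r_0+3}$. The functional $\sigma=\psi\circ\Theta_{r_0+2,1}$ agrees with $\psi$ on $\cR_{r_0+2}$. Taking $X=\Theta_{r_0+2,1}(\min(H,k))$, using Proposition~\ref{loc}(iii) and letting $k\to\infty$, we find $\sigma(H)\leq\frac54\lambda+C$.
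\end{proof}

\subsection{Energy balance}

\begin{lemma}\label{balance}
Let $r+2\ell\leq R-1$, $W=W_{r,\ell}$ and $\delta>0$. Let $\sigma$ be a normal positive functional on $\mathcal B(\cH)$ with $\sigma(H)<\infty$ and $\sigma=\psi$ on $\cR_{r+2\ell}$. Then
\[
\sigma(K)-\sigma\bigl(W^*(K\otimes1)W\bigr)\leq\delta\,\sigma\bigl(W^*(1\otimes Y)W\bigr)+2+\beta^{-1}\bigl(1+\log Z(\beta\delta)\bigr).
\]
\end{lemma}
\begin{proof}
Let $y=\delta Y+\beta^{-1}\log Z(\beta\delta)$, with orthonormal eigenbasis $(v_k)$ and eigenvalues $y_k$. Then $\sum_k\e^{-\beta y_k}=1$. Write $Wv=\sum_kW_kv\otimes v_k$. We have $\sum_kW_k^*W_k=1$, and $W_k\in\cR_{r+\ell}$ by Proposition~\ref{loc}(i). Put $X_k=W_kB\in\cR_{R-1}$.

Let $\nu_k$ be the spectral measure of the Liouvillean of $(\cM,\hat\tau,\hat\omega)$ in the vector $\iota(X_k)\Omega_{\hat\omega}$. By the KMS condition,
\[
\omega(X_k^*\tau_t(X_k))=\int\e^{\ii t\eta}\dd\nu_k(\eta)\quad(|t|\leq1),\qquad
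\int\e^{-\beta\eta}\dd\nu_k(\eta)=\omega(X_kX_k^*)\leq1.
\]
Let $\nu$ be the sum of the $\nu_k$, translated by $y_k$. It has mass $\omega(B^2)\leq1$, and $\int\e^{-\beta\eta}\dd\nu\leq1$. Its Fourier transform $F(t)=\int\e^{\ii t\eta}\dd\nu$ therefore satisfies
\begin{equation}\label{lower}
\int_0^T\mathrm{Im}\,F(t)\,\dd t=\int\frac{1-\cos T\eta}{\eta}\,\dd\nu
\geq-\frac{T^2}2\int_{\eta<0}|\eta|\,\dd\nu\geq-\frac{T^2}{2\beta}.
\end{equation}

On the other hand, let $K'=K\otimes1+1\otimes y$. For $|t|\leq\ell$ we have $F(t)=\omega(Bw(t)\tau_t(B))$, where
\[
w(t)=\sum_k\e^{\ii ty_k}W_k^*\tau_t(W_k)=W^*\e^{\ii tK'}W\e^{-\ii tK}
\]
is a contraction in $\cR_{r+2\ell}$. Hence
\begin{equation}\label{compare}
|F(t)-\sigma(w(t))|=|F(t)-\psi(w(t))|\leq2|t|.
\end{equation}

Let $\zeta$ be the square root of the density matrix of $\sigma$. In the Hilbert--Schmidt scalar product, $\sigma(w(t))=(\e^{-\ii tK'}W\zeta,W\e^{-\ii tK}\zeta)$. By Proposition~\ref{loc}(iii) and (iv), the spectral measures of $K$ in $\zeta$ and of $K'$ in $W\zeta$ have finite first absolute moments. By dominated convergence, $(\e^{-\ii tK}-1)\zeta$ and $(\e^{-\ii tK'}-1)W\zeta$ have norm $o(|t|^{1/2})$. Expanding the scalar product we get
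\[
\sigma(w(t))=\sigma(1)+\ii td+o(t),\qquad d=\sigma(W^*K'W)-\sigma(K).
\]
With \eqref{compare} this gives $\mathrm{Im}\,F(t)\leq(d+2)t+o(t)$ for $t>0$. Letting $T\to0$ in \eqref{lower} we find $d\geq-2-\beta^{-1}$. Since $\sigma(1)\leq1$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{apriori}}

All constants below are independent of $\omega$, $\lambda$, $\beta\geq\beta_0$ and $|\mu|\le\mu_0$. Let $r+2\ell\leq r_0+2$, and let $W$, $\sigma$ be as in Lemma~\ref{balance}. By Proposition~\ref{loc}(ii), $W^*(Q\otimes1+1\otimes Q)W=Q$. So Proposition~\ref{loc}(iii) can be written as
\[
W^*(1\otimes H)W\leq\tfrac14H+C\ell^{-p}+K-W^*(K\otimes1)W.
\]
We evaluate this in $\sigma$ and apply Lemma~\ref{balance} with $\delta=\ell^p/(4C)$, where $C,p$ are the constants of Proposition~\ref{loc}(iv). Using \eqref{Z} we obtain
\[
\sigma\circ\Theta_{r,\ell}(H)\leq\tfrac12\sigma(H)+C'\ell^{-2p}.
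\]
The functional $\sigma\circ\Theta_{r,\ell}$ agrees with $\psi$ on $\cR_r$. Taking the infimum over $\sigma$ gives
\begin{equation}\label{iter}
E(r)\leq\tfrac12E(r+2\ell)+C'\ell^{-2p}.
\end{equation}

We iterate \eqref{iter}, starting from $r=r_0+1$, with $\ell_k=(2k)^{-2}$, $k\geq1$. Note that $\sum_k2\ell_k<1$. After $k$ steps the remainder is at most $2^{-k}E(r_0+2)$, which tends to $0$ by Lemma~\ref{finite}. Therefore
\[
E(r_0+1)\leq C'\sum_{k\geq1}2^{1-k}(2k)^{4p}.
\]

If $\sigma=\psi$ on $\cR_{r_0+1}$, then $\sigma\circ\Theta_{r_0,1}=\psi\circ\Theta_{r_0,1}$. So Proposition~\ref{loc}(iv) gives $\psi\circ\Theta_{r_0,1}(Y)\leq C''$. We let $\lambda\to\infty$ and obtain, by lower semicontinuity,
\[
\omega\circ\Theta_{r_0,1}(Y)\leq C''.
\]
The state $\omega\circ\Theta_{r_0,1}$ extends $\omega_{|\cR_{r_0}}$. Since $Y$ has compact resolvent, the normal states $\sigma$ on $\mathcal B(\cH)$ with $\sigma(Y)\leq C''$ form a norm compact set. \qed

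\section{Existence of KMS states}\label{s6}

For $|\mu|\geq m$ there is no free KMS state to perturb. We use Gibbs states of a confined Hamiltonian instead.

\begin{proposition}\label{box}
For all $r,\beta>0$ and $\mu\in\rr$ there is a local $(\beta,\mu)$-KMS state on $\cR_r$.
\end{proposition}
\begin{proof}
Apply Proposition~\ref{loc} with $R=r+1$, $\ell=1$ and $\mu_0=4|\mu|$. Let $\gamma=1+2|\mu|\,\|\jj\|$, and let $\hat H$ be the selfadjoint operator associated to the closed form
\[
H+\gamma\,W^*(Y\otimes1)W,
\]
whose domain contains $\cD$. By (ii), $\hat H$ commutes with $Q$.

By (iii) with $\pm4\mu$ in place of $\mu$, we have $\pm\mu W^*(1\otimes Q)W\leq\frac12H+C$. Moreover $\pm\mu Q\leq\frac\gamma2Y$. Using (ii) again,
\[
\pm\mu Q=\pm\mu W^*(Q\otimes1+1\otimes Q)W\leq\tfrac12\hat H+C.
\]
So $\hat K=\hat H-\mu Q\geq\frac12\hat H-C$. By (iv), $\hat H\geq C^{-1}W^*(Y\otimes1+1\otimes Y)W$. As $W$ is an isometry, the min-max principle and \eqref{Z} show that $\e^{-\beta\hat K}$ is of trace class. It defines a normal $\beta$-KMS state on $\mathcal B(\cH)$ for the dynamics generated by $\hat K$.

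It remains to identify this dynamics inside $I_r$. The bounded operators $Y_k=\gamma W^*(\min(Y,k)\otimes1)W$ commute with $\cR_r$, by (i). Let $A\in\cR_{r'}$ and $r'+|t|\leq r$. By (F4) and the Dyson expansion,
\[
\e^{\ii t(H+Y_k)}A\,\e^{-\ii t(H+Y_k)}=\e^{\ii tH}A\,\e^{-\ii tH}.
\]
By monotone convergence of forms, $H+Y_k\to\hat H$ in the strong resolvent sense. Hence $\e^{\ii t\hat K}A\e^{-\ii t\hat K}=\tau_t^\mu(A)$.
\end{proof}

\begin{proposition}\label{limit}
Let $R_k\to\infty$ and $(\beta_k,\mu_k)\to(\beta,\mu)$ with $\beta>0$. Let $\omega_k$ be a local $(\beta_k,\mu_k)$-KMS state on $\cR_{R_k}$. Then a subsequence converges, in norm on each $\cR_r$, to a $(\beta,\mu)$-KMS state.
\end{proposition}
\begin{proof}
Theorem~\ref{apriori} and a diagonal argument give a subsequence converging in this sense to a locally normal state $\omega$ on $\cA$.

Let $A,B\in\cR_r$, and let $F_k$ be the KMS function of their images in the $k$-th system. The functions $F_k(\beta_kz/\beta)$ are bounded by $\|A\|\|B\|$ on the strip of width $\beta$. The map $(t,\mu)\mapsto\tau_t^\mu(B)$ is strongly continuous, and for bounded $t$ it stays in a fixed local algebra. So the boundary values converge pointwise to the continuous functions $\omega(A\tau_t^\mu(B))$ and $\omega(\tau_t^\mu(B)A)$.

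By the Poisson formula for the strip, the functions converge in the interior to the Poisson integral of these limits. This integral is therefore holomorphic, and it is continuous up to the boundary. The maximum principle extends the KMS condition to all $A,B\in\cA$.
\end{proof}

\section{Uniqueness of KMS states}\label{s7}

Fix $\beta$ and $\mu$. Three copies of the system form a model of the type of Subsection~\ref{dyn}, with $3N$ components. We denote its local algebras by $\cR^3(I)=\cR(I)^{\bar\otimes3}$, its dynamics by $\tau$, and its generators $H_g-\mu Q$ by $K_g$. Let $\varsigma$ be the automorphism of $\mathcal B(\cH^{\otimes3})$ which permutes the copies cyclically. We take three copies because a cyclic permutation, unlike a transposition, is a rotation.

\subsection{Local permutations}

Choose a smooth map $O\colon\rr\to SO(3)$ which equals $1$ for $x\leq0$ and the cyclic permutation matrix for $x\geq1$. In momentum space the kernel of $\epsilon^{-1/2}[\epsilon,O]\epsilon^{-1/2}$ is bounded by
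\[
C\,|\widehat{O'}(k-k')|\,\epsilon(k)^{-1/2}\epsilon(k')^{-1/2},
\]
which is square integrable. By Shale's theorem there is a unitary $u$ on $\cH^{\otimes3}$ with $u^*\Phi u=O\Phi$ and $u^*\Pi u=O\Pi$. The map $A\mapsto u^*Au$ preserves each $\cR^3(I)$. It is the identity if $I\subset\,]-\infty,0[$, and equals $\varsigma$ if $I\subset\,]1,\infty[$.

\begin{lemma}\label{cocycle}
For $|t|\leq1$ and $g=1$ on $[-1,2]$, the unitary $w(t)=u^*\e^{\ii tK_g}u\,\e^{-\ii tK_g}$ belongs to $\cR^3(]-1,2[)$ and does not depend on $g$.
\end{lemma}
\begin{proof}
The dynamics commutes with $\varsigma$. By (F4), $w(t)$ thus commutes with $\cR^3(J)$ whenever $J\cap\,]-1,2[\,=\emptyset$. The first claim follows from (F1).

For $0\le d\leq1$ let $\mathcal C_d$ be the commutant of the $\varsigma$-invariant elements of all $\cR^3(J)$ with $J\cap[-d,1+d]=\emptyset$. Then $u\in\mathcal C_0$. The free dynamics, generated by $H_0-\mu Q$, maps $\mathcal C_d$ into $\mathcal C_{d+|t|}$.

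Split $V(g)$ into the three commuting $\varsigma$-invariant parts which come from $[-d,1+d]$ and from its left and right. The outer parts commute with $\mathcal C_d$. Hence conjugation by $\e^{\ii tV(g)}$ preserves $\mathcal C_d$, and its action on $\mathcal C_d$ does not depend on $g$. By Trotter's formula, $\e^{\ii tK_g}u\,\e^{-\ii tK_g}$ does not depend on $g$.
\end{proof}

Let $u_x$ be the translate of $u$ by $x$, and set $U_l=u_{-l}u_l^*$ for $l\geq2$. By (F1), $U_l\in\cR^3(]-l,l+1[)$. Moreover
\begin{equation}\label{perm}
U_l^*AU_l=\varsigma(A),\qquad A\in\cR^3(I_{l-1}).
\end{equation}
Put $\tilde w(t)=u\,w(t)^*u^*\in\cR^3(]-1,2[)$. We apply Lemma~\ref{cocycle} at $-l$ and at $l$, with one $g$ equal to $1$ on a large interval. Since $u_l$ commutes with $\alpha_{-l}(w(t))$, we obtain
\begin{equation}\label{factor}
U_l^*\tau_t(U_l)=\alpha_{-l}(w(t))\,\alpha_l(\tilde w(t)),\qquad|t|\leq1.
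\end{equation}

\subsection{Comparison of two KMS states}

\begin{lemma}\label{dom}
If $\omega_1,\omega_2$ are $(\beta,\mu)$-KMS states, there is a constant $C$ such that
\[
\omega_2(A^*A)^{1/2}\leq C\,\omega_1(A^*A)^{1/2}+\tfrac12\|A\|,\qquad A\in\cA.
\]
\end{lemma}
\begin{proof}
By local normality, $\rho=\pi_{\omega_1}\otimes\pi_{\omega_2}\otimes\pi_{\omega_2}$ extends normally to each $\cR^3(I)$. Let $\cM$ be the von Neumann algebra which it generates, $\Xi$ the product of the GNS vectors, and $L$ the sum of the Liouvilleans. The modular operator of $(\cM,\Xi)$ is $\e^{-\beta L}$; let $J$ be the modular conjugation. By \eqref{factor},
\[
\|(\e^{\ii tL}-1)\rho(U_l)\Xi\|\leq\|\rho(\alpha_{-l}(w(t)-1))\Xi\|+\|\rho(\alpha_l(\tilde w(t)-1))\Xi\|.
\]
The translates $\omega_i\circ\alpha_x$ are KMS states. By Theorem~\ref{apriori} the states $(\Xi,\rho(\alpha_x(\cdot))\Xi)$, $x\in\rr$, lie in a norm compact set of normal states on $\cR^3(I_2)$. As $t\to0$, the unitaries $w(t)$ and $\tilde w(t)$ tend strongly to $1$. So the right-hand side tends to $0$, {\em uniformly in $l$}.

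Let $f$ be the centered Gaussian density of variance $\delta^2$, and set
\[
X_l=\int f(t)\,\e^{\ii tL}\rho(U_l)\e^{-\ii tL}\dd t\in\cM.
\]
We can fix $\delta>0$ so that $\|(X_l-\rho(U_l))\Xi\|\leq\frac12$ for all $l$. The operator $X_l$ is entire for the modular group, so $X_l\Xi=X_l'\Xi$ with
\[
X_l'=J\e^{-\beta L/2}X_l^*\e^{\beta L/2}J\in\cM',\qquad\|X_l'\|\leq C:=\e^{\beta^2/(8\delta^2)}.
\]
Let $A$ be local and $\hat A=\rho(A\otimes1\otimes1)$. For large $l$, \eqref{perm} gives
\[
\omega_2(A^*A)^{1/2}=\|\hat A\rho(U_l)\Xi\|\leq\|X_l'\hat A\Xi\|+\tfrac12\|A\|\leq C\,\omega_1(A^*A)^{1/2}+\tfrac12\|A\|.
\]
The general case follows by norm continuity.
\end{proof}

\begin{proposition}\label{unique}
There is at most one $(\beta,\mu)$-KMS state, and it is a factor state.
\end{proposition}
\begin{proof}
Let $\omega$ be a KMS state, and suppose that $e\neq0,1$ is a central projection in $\pi_\omega(\cA)''$. The normalizations $\omega_1,\omega_2$ of $\omega(e\,\cdot)$ and $\omega((1-e)\,\cdot)$ are KMS states. By Kaplansky's theorem there is a net $A_i$ in the unit ball of $\cA$ with $\pi_\omega(A_i)\to1-e$ strongly. Lemma~\ref{dom} then gives $1\leq\frac12$. So every KMS state is a factor state.

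If $\omega',\omega''$ are KMS states, so is $\omega=\frac12(\omega'+\omega'')$. Since $\omega'\leq2\omega$, the state $\omega'$ extends to a normal KMS state on the factor $\pi_\omega(\cA)''$. A factor has at most one normal $\beta$-KMS state for a given dynamics \cite[Prop.~5.3.29]{BR}. Hence $\omega'=\omega=\omega''$.
\end{proof}

\section{Scalar quantum fields at positive temperature and arbitrary chemical potential}\label{s8}

\subsection{Polynomial interactions}

The following theorem covers the neutral $P(\phi)_2$ model with $\deg P\geq4$, and the charged $P(\varphi^*\varphi)_2$ model with $P$ of degree at least $2$ in $\varphi^*\varphi$, for all polynomials which are bounded from below.

\begin{theorem}\label{main}
Assume \eqref{hyp}. For all $\beta>0$ and $\mu\in\rr$ the following statements hold.
\begin{itemize}
\item[(i)] There is exactly one $(\beta,\mu)$-KMS state $\omega_{\beta,\mu}$ on $\cA$. It is a locally normal factor state.
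\item[(ii)] Let $R_k\to\infty$, $(\beta_k,\mu_k)\to(\beta,\mu)$, and let $\omega_k$ be any local $(\beta_k,\mu_k)$-KMS state on $\cR_{R_k}$. Then $\omega_k\to\omega_{\beta,\mu}$ in norm on each $\cR_r$. In particular $\omega_{\beta,\mu}$ is continuous in $(\beta,\mu)$ in this sense.
\item[(iii)] $\omega_{\beta,\mu}$ is invariant under every automorphism commuting with $\tau^\mu$, in particular under space-time translations and gauge transformations.
\item[(iv)] For $A\in\cA$ and $\delta>0$ there is $r$ such that
\[
|\omega_{\beta,\mu}(AB)-\omega_{\beta,\mu}(A)\,\omega_{\beta,\mu}(B)|\leq\delta\|B\|
\]
for all $B\in\cR(J)$ with $J\cap I_r=\emptyset$.
\end{itemize}
\end{theorem}
\begin{proof}
Part (i) follows from Propositions~\ref{box}, \ref{limit} and \ref{unique}. Part (ii) follows by applying Proposition~\ref{limit} and (i) to every subsequence. Part (iii) is a consequence of uniqueness. Part (iv) holds for every locally normal factor state \cite[Thm.~2.6.10]{BR}.
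\end{proof}

Let us compare this with the states $\omega_g$ constructed in \cite[Subsect.~9.6]{GeJ1} for $\mu=0$ and a spatial cutoff $0\leq g\in L^1\cap L^2$. They are normal KMS states in the Araki--Woods representation, for the dynamics generated by $L+V(g)$, where $L$ is the free Liouvillean and the sum is essentially selfadjoint. This representation is normal on each $\cR(I)$ \cite{GeJ2}. By Trotter's formula the dynamics acts on $\cA$ as the group $\tau^{(g)}$ obtained from (F4) with coupling function $g$.

If $g=1$ on $I_R$, then $\omega_g$ is thus a local $(\beta,0)$-KMS state on $\cR_R$. By (ii) these states converge locally in norm to $\omega_{\beta,0}$ as $R\to\infty$, whatever $g$ is outside $I_R$. In the neutral case $\omega_{\beta,0}$ is therefore the state of \cite{GeJ2}.

\subsection{The free field and the exponential interaction}

The remaining model of \cite{GeJ1} has $N=1$ and $V(g)=\int g(x)\wick{\e^{\alpha\phi(x)}}\dd x$, with $0<|\alpha|<\sqrt{2\pi}$. Here $H_0+V(g)$ is essentially selfadjoint and (F4) holds \cite{HK1}. So there is again a dynamics $\tau$ without cutoff on $\cA$, and the above description of $\omega_g$ and $\tau^{(g)}$ remains valid. The next result shows that Theorem~\ref{main} needs an interaction which confines the field more strongly than a mass term in every direction.

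\begin{proposition}
For the free neutral field and for the exponential interaction there are uncountably many $\beta$-KMS states on $\cA$, for every $\beta>0$.
\end{proposition}
\begin{proof}
For $\lambda>0$ let $\eta_\lambda(x)=-\lambda\alpha^{-1}\cosh mx$. The shift $\phi\mapsto\phi+\eta_\lambda$, $\pi\mapsto\pi$ is implemented on each $\cR(I)$ by a Weyl operator, so it defines an automorphism $\mathsf s_\lambda$ of $\cA$. Since $\eta_\lambda''=m^2\eta_\lambda$, it commutes with the free dynamics. It maps $V(1_J)$ to $V(1_Jg_\lambda)$, where
\[
g_\lambda=\e^{-\lambda\cosh mx}\in L^1\cap L^2.
\]
By Trotter's formula $\mathsf s_\lambda\circ\tau_t=\tau_t^{(g_\lambda)}\circ\mathsf s_\lambda$. Hence $\omega^\lambda=\omega_{g_\lambda}\circ\mathsf s_\lambda$ is a $\beta$-KMS state for $\tau$.

Let $0\leq f\in C_0^\infty(\rr)$, $f\ne0$, and $f_x=f(\cdot-x)$. In the Araki--Woods representation, $\e^{\ii t\phi(f_x)}$ converges weakly as $x\to\infty$ to a non-zero multiple $\kappa(t)$ of the identity. Therefore
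\[
\e^{-\ii t(\eta_\lambda,f_x)}\,\omega^\lambda(\e^{\ii t\phi(f_x)})\to\kappa(t).
\]
If $\omega^\lambda=\omega^{\lambda'}$, then $\e^{\ii t(\eta_\lambda-\eta_{\lambda'},f_x)}\to1$ for all $t$. For $\lambda\neq\lambda'$ we have $|(\eta_\lambda-\eta_{\lambda'},f_x)|\to\infty$, and integrating over $t\in[0,1]$ gives a contradiction.

For the free field, use the same shifts with $\alpha=1$, and the quasi-free KMS state in place of $\omega_{g_\lambda}$.
\end{proof}

\end{document}
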